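# Outer automorphism groups of compact special groups are of type VF

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the fundamental group of a compact special cube complex. We prove that $\mathrm{Out}(G)$ has a finite-index subgroup with a finite classifying space. In particular, it is finitely presented. The same holds for the subgroup acting trivially on any finite family of finitely generated subgroups. We deduce this from a structure theorem: these groups are virtually iterated extensions of polycyclic groups, special groups, and finite-index subgroups of $\mathrm{GL}_n(\mathbb Z)$, mapping class groups and Fouxe-Rabinovitch groups.

## 1. Introduction

A group is *special* if it is the fundamental group of a compact special cube complex [HW]. Equivalently, it is a convex-cocompact subgroup of a right-angled Artin group (RAAG). A group is of *type F* if it has a finite classifying space, and of *type VF* if some finite-index subgroup is of type F.

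An automorphism of $G$ is *inner on* $H\le G$ if it agrees on $H$ with conjugation by an element of $G$. For a family $\mathcal H$ of subgroups, $\mathrm{Out}(G;\mathcal H^t)$ is the group of outer automorphisms that are inner on each member of $\mathcal H$.

### Previous results

Fioravanti began the structural study of $\mathrm{Out}(G)$ for special $G$ in [F1], and conjectured that it is finitely generated. In [F2] he proved that it has finite virtual cohomological dimension and satisfies the Tits alternative. In [F3] he proved finite generation of $\mathrm{Out}(G)$, and of $\mathrm{Out}(G;\mathcal H^t)$ for finite families of finitely generated subgroups. Residual finiteness is due to Antolín, Minasyan and Sisto [AMS]. To my knowledge, finite presentability was open.

Type VF was known for particular classes:

- free abelian, free and surface groups [BS, CV, Iv];
- toral relatively hyperbolic groups, including the relative version (Guirardel–Levitt [GL3]);
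- RAAGs, also relative to standard subgroups (Day–Wade [DW]).

For RAAGs, Day [Da] proved that stabilisers of tuples of conjugacy classes are finitely presented. Abgrall [Ab] treated relative groups of untwisted automorphisms.

### Results

**Theorem A.** *Let $G$ be a special group and $\mathcal H$ a finite family of finitely generated subgroups. Then $\mathrm{Out}(G;\mathcal H^t)$ is of type VF. In particular, $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ are of type VF, and hence finitely presented.*

This applies to finite-index subgroups of RAAGs, to commutator subgroups of right-angled Coxeter groups, and to graph braid groups. No quasiconvexity is required of the members of $\mathcal H$, and the relative statement appears to be new even for RAAGs.

Theorem A follows from an extension of the Day–Wade decomposition to all special groups.

**Theorem B.** *With $G$ and $\mathcal H$ as above, $\mathrm{Out}(G;\mathcal H^t)$ has a finite-index subgroup with a finite subnormal series in which every factor is of type F and is one of the following:*

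1. *a virtually polycyclic group;*
2. *a special group;*
3. *a finite-index subgroup of some $\mathrm{GL}_n(\mathbb Z)$;*
4. *a finite-index subgroup of the mapping class group of a compact surface;*
5. *a finite-index subgroup of a Fouxe-Rabinovitch group $\mathrm{Out}(Q;\{L_1,\dots,L_k\}^t)$, where $Q=L_1*\dots*L_k*\mathbb F_r$, the $L_i$ are special and $\mathbb F_r$ is free.*

Type F is closed under extensions, and $\mathrm{Inn}(G)$ is special (§2). So Theorem B implies Theorem A. We do not treat groups that are only virtually special.

### Strategy

The proof does not use the main results of [F2] or [F3], and it contains no shortening argument.

We single out finitely many conjugacy classes of centralisers, called *levels*. Each level $C$ gives a homomorphism $\pi_C$, which records the action on $N_G(C)/C$ and on the pieces of $G$ attached along $C$. It also gives an explicit group of automorphisms $M_C$. The group $M_C$ has large image under $\pi_C$, and finite image under $\pi_{C'}$ unless $C'$ is conjugate into $C$ (§5).

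We then show that little else can occur. After splitting off mapping class groups and arithmetic groups, the automorphisms killed by the relevant $\pi_C$ have bounded length, provided that all powers of finitely many elements are given length one (§§6–8). A group of such automorphisms is virtually polycyclic (§9).

The main tools are the description of centralisers and arc stabilisers in [F1], Guirardel–Levitt's JSJ theory and trees of cylinders [GL4], the Bestvina–Paulin construction, and Guirardel's form of the Rips machine [Gu]. The idea of splitting special groups over centralisers comes from [F1, F2]. The automorphisms in §10 are of the kind called pseudo-twists in [F3].

## 2. Preliminaries

Fix a RAAG $A$ with defining graph $\Gamma$, the universal cover $\mathcal X$ of its Salvetti complex, and a convex-cocompact subgroup $G\le A$.

For $v\in\Gamma$, let $T_v$ be the tree dual to the hyperplanes labelled $v$, and let $\ell_v$ be its translation length function. The conjugacy length of $g\in A$ is $\|g\|=\sum_v\ell_v(g)$. The *support* of $g$ is $\{v:\ell_v(g)>0\}$. The support of a subgroup is the union of the supports of its elements. We may assume that $G$ has support $\Gamma$. **When dealing with subgroups of $G$, we replace $T_v$ by its $G$-minimal subtree.**

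In a tree, $\mathrm{Min}(g)$ is the axis or fixed set of $g$, and $\mathrm{Min}(K)$ is the minimal subtree of a non-elliptic group $K$. An element is *irreducible* if its support is nonempty and is not a join. A *parabolic* subgroup is a conjugate of a subgroup generated by vertices of $\Gamma$. A *centraliser* is a subgroup $Z_G(E)$ with $E\subseteq G$. The centre of $K$ is denoted $Z(K)$.

We use the following facts from [F1].

**(S1)** [Remark 3.7] Every $g\neq1$ is a product of commuting irreducible *components* with disjoint supports, and $Z_A(g)$ is the intersection of their centralisers. A convex-cocompact subgroup containing $g$ contains a power of each component, with exponent bounded in terms of that subgroup. If $a$ is irreducible, then $Z_A(a)=\langle a_0\rangle\times P_a$, where $a_0$ is a root of $a$ and $P_a$ is parabolic. The support of $P_a$ consists of the vertices adjacent to the whole support of $a$.

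**(S2)** [Lemmas 3.5, 3.8, 5.7] Every subgroup $K\le A$ has an element with the same support as $K$, and lies in a parabolic subgroup with that support. If $g$ is loxodromic on $T_v$ with axis $\alpha$, and $\mathrm{Min}(h)\cap\alpha$ is longer than $4\dim\mathcal X\cdot\max(\ell_v(g),\ell_v(h))$, then $h\alpha=\alpha$. The stabiliser of $\alpha$ is $Z_A(a)$, where $a$ is the component of $g$ involving $v$. It acts on $\alpha$ by translations, with kernel $P_a$.

Thus every subgroup acts on $T_v$ in one of three ways. It is *elliptic*, or *lineal* (it translates nontrivially along an invariant line), or of *general type* (it has two loxodromic elements whose axes have bounded overlap). A normal subgroup of a group of general type either fixes the minimal subtree pointwise, or is of general type with the same minimal subtree.

**(S3)** [§§3.3–3.4] The subgroups $G\cap P$ with $P$ parabolic fall into finitely many $G$-conjugacy classes. They are convex-cocompact, as are centralisers, and they include the edge stabilisers of $T_v$. Chains of centralisers have bounded length. No convex-cocompact subgroup is conjugate to a proper subgroup of itself.

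**(S4)** [Remark 3.30, Lemma 3.31, Remark 3.32] Every centraliser has the form
$$K=G\cap(\langle a_1\rangle\times\dots\times\langle a_k\rangle\times P_1\times\dots\times P_r).$$
The direct factors have disjoint supports, and none of these supports is a join. Each $a_i$ has a power in $G$. Each $P_i$ is parabolic, and $G\cap P_i$ is non-abelian with the same support as $P_i$. We call the groups $G\cap P_i$ the *factors* of $K$.

**(S5)** There is $\kappa$ such that, for every $E\le G$ elliptic on $T_v$, the group $Z_G(E)$ has at most $\kappa$ orbits of edges in $\mathrm{Fix}(E)$. This is Lemma 3.22(2), applied to the pointwise stabiliser of $\mathrm{Fix}(E)$.

Convex subcomplexes of a product are products. So if $K$ is convex-cocompact in a product $P\times P'$ of parabolics, its projection to $P$ is convex-cocompact and contains $K\cap P$ with finite index. Applying (S4) to $K$ itself shows that $K/Z(K)$ is special whenever $K$ is.

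A set $\Phi$ of automorphisms is *$v$-bounded on* $K\le G$ if $\{\ell_v(\varphi(k)):\varphi\in\Phi\}$ is bounded for each $k\in K$. If $K$ has a finite generating set $S$, this means that each $\varphi(S)$ moves some point of $T_v$ a uniformly bounded distance.

**Lemma 2.1.** *Let $H$ be finitely generated and $K\le A$ convex-cocompact. Consider a set of homomorphisms $\varphi:H\to K$ on which $\|\varphi(h)\|$ is bounded whenever $h$ is a generator or a product of two generators. This set is finite up to conjugation in $K$.*

*Proof.* The minimal set of $g$ in $\mathcal X$ is convex and projects onto its minimal set in the full tree $T_v$. Summing over $v$, the minimal sets of $g$ and $h$ are at distance at most $\|gh\|$. Apply Helly's property to the convex hulls of bounded neighbourhoods of the minimal sets. This gives a vertex moved a bounded distance by the images of all generators. Project it to a $K$-cocompact convex subcomplex and translate it into a finite fundamental domain. ∎

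The next lemma uses the Tits representation of a right-angled Coxeter group, in the form of the "numbers game".

**Lemma 2.2.** *There are $c>0$ and a homomorphism $\rho:A\to\mathrm{GL}_N(\mathbb Z[t])$ with $\rho\equiv1\pmod t$, such that the specialisation $\rho_3(g)$ at $t=3$ has spectral radius at least $e^{c\|g\|}$.*

*Proof.* Let $I$ contain two indices $v,v'$ for each vertex $v$. Call distinct indices *linked* if their vertices are equal or non-adjacent. The *move* $r_i$ acts on $f\in\mathbb Z[t]^I$ by adding $tf(i)$ to $f(j)$ for each $j$ linked to $i$, and then negating $f(i)$. The moves are involutions, and unlinked moves commute. Put $\rho(v)=(r_vr_{v'})^2$.

A reduced word of length $n$ gives $4n$ moves. Between any two moves at the same index there is a move at a linked index. Set $t=3$ and apply these moves to $(1,\dots,1)$. The *value* of a move at $i$ is $f(i)$ just before the move.

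We claim that each value is at least $1$, and at least twice every earlier value at a linked index. Consider a move at $j$. If there is no earlier linked move, its value is $1$. Otherwise, let $y$ be the value of the previous move at $j$, with $y=0$ if there is none. Let $x$ be the largest value of a move linked to $j$ since then. By induction $x\ge2y$, and $x$ is the largest of all earlier values linked to $j$. The new value is at least $3x-y\ge2x$. This proves the claim.

Some index is moved at least $4n/|I|$ times, so the largest value is exponential in $n$. After a move of largest value, its coordinate never changes again. Apply this to the powers of a cyclically reduced conjugate of $g$. ∎

In particular $\rho_3$ is faithful, and the characteristic polynomial of $\rho_3(g)$ bounds $\|g\|$.

**Lemma 2.3.** *Let $\mathcal K_1\subseteq\mathcal K_2\subseteq\cdots$ be finite families of arbitrary subgroups of $G$. For large $i$, the group $\mathrm{Out}(G;\mathcal K_{i+1}^t)$ has finite index in $\mathrm{Out}(G;\mathcal K_i^t)$.*

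*Proof.* On the variety $\mathrm{Hom}(G,\mathrm{GL}_N(\mathbb C))$, consider the equations saying that $\sigma(h)$ and $\rho_3(h)$ have the same characteristic polynomial, for all $h$ in all members of all $\mathcal K_i$. By Hilbert's basis theorem, they follow from those for some $\mathcal K_{i_0}$. Taking $\sigma=\rho_3\varphi$, we see that each $\|\varphi(h)\|$ is bounded on $\mathrm{Out}(G;\mathcal K_{i_0}^t)$.

By the basis theorem again, each $H\le G$ has a finitely generated subgroup $H_0$ such that every automorphism fixing $H_0$ pointwise fixes $H$ pointwise. For $H\in\mathcal K_i$, Lemma 2.1 shows that the conjugacy class of the inclusion $H_0\to G$ has finite orbit under $\mathrm{Out}(G;\mathcal K_{i_0}^t)$. ∎

## 3. Levels and line groups

Let $F=G\cap P$ be a factor of some centraliser, and write $N_A(P)=P\times P^\perp$. Choose $g\in F$ of full support. Then $g$ is irreducible, $P_g=P^\perp$, and $P$ is the least parabolic subgroup containing $g$.

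Let $v$ lie in the support of $F$. Since $Z_P(g)$ is cyclic and $F$ is not, $F$ is of general type on $T_v$. The pointwise stabiliser of $\mathrm{Min}(F)$ in $A$ is $P^\perp$. Hence
$$Z_A(N)=P^\perp\quad\text{for every nontrivial normal subgroup }N\text{ of }F.\tag{3.1}$$
If $F$ lies in a centraliser $K$, then $g$ is irreducible and non-central in $K$. So $g$, and therefore $F$, lies in a factor of $K$.

**Definition.** A *level* is a subgroup $C=Z_G(F)=G\cap P^\perp$, where $F$ is a factor of some centraliser.

Suppose that $Z_G(F)\le Z_G(F')$ are levels, with $F$ a factor of $K$. Then $F'\le Z_GZ_G(F)\le K$, and $F'$ commutes with the other factors of $K$. Thus $F'\le F$. In particular $C$ determines $F$. We write $F_C=F$ and
$$\Gamma_C=\text{support of }F,\qquad W_C=N_G(C)=G\cap(P\times P^\perp),\qquad Q_C=W_C/C.$$

We identify $Q_C$ with the projection of $W_C$ to $P$. It is convex-cocompact, has trivial centre, and contains $F_C$ as a normal subgroup of finite index. The group $W_C$ is self-normalising, because $F_C$ is the set of its elements with support in $\Gamma_C$.

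Let $\mathcal C_v$ be the set of levels with $v\in\Gamma_C$. Any level contained in a member of $\mathcal C_v$ belongs to $\mathcal C_v$. For $C\in\mathcal C_v$, put $U_C=\mathrm{Min}(F_C)\subseteq T_v$. This subtree is $W_C$-invariant and is fixed pointwise by $C$. When $v$ is fixed, we call a subgroup *low* if it lies in a member of $\mathcal C_v$.

**Lemma 3.1.**

1. *There are finitely many conjugacy classes of levels, and $\mathrm{Aut}(G)$ permutes them.*
2. *A subgroup $E\le G$ is low if and only if $Z_G(E)$ is of general type on $T_v$. In that case there is a least $C(E)\in\mathcal C_v$ containing $E$, and $\mathrm{Fix}(E)$ lies in the $\kappa$-neighbourhood of $U_{C(E)}$.*

*Proof.* (1) Finiteness follows from (S3). Let $F$ be a factor of $K$, and let $\varphi\in\mathrm{Aut}(G)$. Then $\varphi(F)$ is normal in the centraliser $\varphi(K)$. Write the factors of $\varphi(K)$ as $F_i'=G\cap P_i'$.

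If $\varphi(F)$ projects nontrivially to $P_i'$, then $[\varphi(F),F_i']$ is a nontrivial normal subgroup of $\varphi(F)$ contained in $F_i'$. By (3.1), two such subgroups cannot commute. So this happens for exactly one $i$. Then $\varphi([F,F])$ is a nontrivial normal subgroup of $F_i'$, and (3.1) gives $\varphi(Z_G(F))=Z_G(F_i')$.

(2) The group $Z_G(E)$ is of general type exactly when it has a factor $F$ involving $v$. In that case $E\le Z_G(F)$. Conversely, if $E\le C'\in\mathcal C_v$, then $F_{C'}$ lies in a factor of $Z_G(E)$, necessarily the one involving $v$. So $Z_G(F)\le C'$. The last assertion follows from (S5), since $\mathrm{Min}(Z_G(E))=\mathrm{Min}(F)$. ∎

For irreducible $a\in G$, put $a^\perp=G\cap P_a$, so that $Z_G(a)/a^\perp\cong\mathbb Z$. Call $a$ *isolated* if it is central in $Z_G(a^\perp)$. We then call $Z_G(a)$ an *isolated line group*.

If $a$ is not isolated, it lies in a factor $F$ of $Z_G(a^\perp)$, and $a^\perp\le Z_G(F)\le a^\perp$. So $C=a^\perp$ is a level, $a\in F_C$, and $Z_G(a)\le W_C$.

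**Lemma 3.2.** *Isolated line groups fall into finitely many conjugacy classes, each with finite $\mathrm{Aut}(G)$-orbit. Every irreducible central element of a level, or of an isolated line group, is isolated.*

*Proof.* Let $a$ be isolated, and let $P$ be the least parabolic subgroup containing it. The normaliser of $a^\perp$ normalises the centre of $Z_G(a^\perp)$, so it preserves the axis of $a$. It follows that $Z_G(a)=G\cap(P\times P_a)$. By (S3) there are finitely many conjugacy classes.

The group $D=Z_G(a)$ has the following property, which is invariant under automorphisms:

> There is no level $C$ such that $D\le W_C$ with infinite cyclic image in $Q_C$.

Indeed, for such a level, $a$ lies in $C$ or in $F_C$. In the first case $F_C\le D$, so the image is not cyclic. In the second, $C\le a^\perp$, and equality holds because both have quotient $\mathbb Z$ in $D$. Then $a$ is not isolated.

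Consequently, no $\varphi(D)$ has a non-isolated irreducible central element. By (S1), $\varphi(D)=Z_G(\varphi(a))$ is an intersection of isolated line groups. It is therefore the intersection of $G$ with a parabolic subgroup, and (S3) gives finiteness of the orbit.

Finally, suppose that $b$ is irreducible, non-isolated and central in a level $C$. The level $C'=b^\perp$ contains $F_C$, so $b\in F_{C'}\le C$. This is impossible, since $F_{C'}$ has trivial centre. ∎

Let $\mathrm{Aut}^0(G)$ be the finite-index subgroup preserving the conjugacy class of every level and every isolated line group. Let $\mathrm{Out}^0(G)$ be its image. Define the family of *line groups*
$$\mathcal D_v=\{\varphi(Z_G(a)):\ \varphi\in\mathrm{Aut}^0(G),\ a\in G\text{ irreducible},\ \ell_v(a)>0\}.$$

A non-isolated $D\in\mathcal D_v$ has a normal subgroup $C\in\mathcal C_v$ with $D/C\cong\mathbb Z$, and $C$ contains every low subgroup of $D$. No member of $\mathcal D_v$ is low or of general type. If $\varphi(E)$ is lineal for some $\varphi\in\mathrm{Aut}^0(G)$, then $E$ lies in a member of $\mathcal D_v$.

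**Lemma 3.3.** *Distinct members of $\mathcal D_v$ have low intersection. In particular, a lineal member is the full stabiliser of its line.*

*Proof.* Suppose that $E=D\cap D'$ is not low. Applying an automorphism, assume that $D=Z_G(a)$ with $a$ irreducible and loxodromic. Write $D'=Z_G(z)$. The group $Z_G(E)$ contains $a$ and is not of general type, so it lies in $D$. Hence $z\in D$, that is, $a\in D'$. As $D'$ is not of general type, it preserves the axis of $a$. Thus $D'\le D$, and by symmetry $D'=D$. ∎

## 4. Trees and constraints

Simplicial $G$-trees are cocompact and without inversions. They may be non-minimal, or a point.

A tree is *over* a conjugation-invariant family $\mathcal A$ if each edge stabiliser is **contained in** a member of $\mathcal A$. It is *relative to* $\mathcal K$ if the members of $\mathcal K$ are elliptic. One tree *dominates* another if it maps equivariantly to it. We use three standard constructions.

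**(T1)** [GL4, Theorem 2.20] Let $\mathcal K$ consist of finitely many conjugacy classes of finitely generated subgroups. Suppose that every member of $\mathcal A$ is elliptic in every tree over $\mathcal A$ relative to $\mathcal K$. Since $G$ is finitely presented, one of these trees dominates all the others and has finitely generated edge and vertex stabilisers. We call it a *maximal* tree. Its elliptic subgroups depend only on $\mathcal A$ and $\mathcal K$.

**(T2)** A vertex $y$ can be blown up to any $G_y$-tree in which the incident edge groups are elliptic. In particular, if the edge groups of $T$ are elliptic in $T'$, then $T$ has a refinement dominating $T'$. Its edge groups fix edges of $T$ or $T'$, and subgroups elliptic in both trees remain elliptic [GL4, Proposition 2.2].

**(T3)** Given an invariant family of subtrees, no two sharing an edge, we can *cone them off*: replace each by the cone on its vertex set. The result is a tree.

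**Lemma 4.1.** *Members of $\mathcal C_v$ are elliptic in every tree over $\mathcal C_v\cup\mathcal D_v$. Isolated members of $\mathcal D_v$ are elliptic in every tree over $\mathcal C_v$.*

*Proof.* If $C\in\mathcal C_v$ had a hyperbolic element, $[F_C,F_C]$ would fix its axis pointwise. But this group is of general type on $T_v$, and the edge groups are not.

Now let $D=Z_G(a)$ be isolated, and consider a tree over $\mathcal C_v$. If $a$ is elliptic, it fixes a unique vertex, which $D$ then fixes. Otherwise $D$ translates along the axis of $a$, with low kernel. This kernel lies in $a^\perp$ and has quotient $\mathbb Z$, so it equals $a^\perp$. But $a^\perp$ is not low, since $Z_G(a^\perp)$ is lineal. ∎

The next lemma is a simple instance of the idea behind Guirardel's core of two trees.

**Lemma 4.2.** *Let $T$ be a $G$-tree. Assign equivariantly, to each vertex $y$ in some invariant set, a $G_y$-cocompact subtree $\tau(y)\subseteq T_v$. Then one can assign equivariantly to each edge $e$ of $T$ a set $\nu(e)$ of edges of $T_v$, consisting of finitely many $G_e$-orbits, with the following property. An edge $\varepsilon\subseteq\tau(y)$ belongs to $\nu(e)$ whenever $e$ separates $y$ from either*

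- *a vertex $y'$ with $\varepsilon\subseteq\tau(y')$, or*
- *the nonempty fixed set in $T$ of a subgroup of $G_\varepsilon$.*

*Proof.* The pairs $(\varepsilon,y)$ with $\varepsilon\subseteq\tau(y)$ form finitely many $G$-orbits. Since $G_\varepsilon$ is finitely generated, we can choose equivariantly a nonempty $G_\varepsilon$-cocompact subtree $T_\varepsilon\subseteq T$ containing all such $y$. It meets the fixed set of every elliptic subgroup of $G_\varepsilon$. Put $\nu(e)=\{\varepsilon:e\subseteq T_\varepsilon\}$. The pairs $(\varepsilon,e)$ with $e\subseteq T_\varepsilon$ again form finitely many orbits. ∎

**Lemma 4.3 (extension).** *Let $W_C$ be the stabiliser of a vertex $w$ of a $G$-tree. Let $E_1,\dots,E_n\le W_C$ include the stabilisers of representatives $e_i$ of the $W_C$-orbits of edges at $w$. Consider the group of tuples $(\psi,u_1,\dots,u_n)$, where $\psi\in\mathrm{Aut}(Q_C)$ agrees with conjugation by $u_i\in Q_C$ on the image of $E_i$.*

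*A finite-index subgroup has a homomorphism to $\mathrm{Out}(G)$ with the following properties. The image of a tuple has a representative that fixes $C$ pointwise, induces $\psi$ on $Q_C$, and acts on the tree by fixing $w$ and sending $e_i$ to $u_ie_i$. It is inner on each $E_i$ and on the stabiliser of every vertex outside $Gw$. The image group is $v$-bounded on $G$ for every $v\notin\Gamma_C$.*

*Proof.* Take the tuples for which $\psi$ preserves $F_C$ and is trivial on $Q_C/F_C$, and all $u_i$ lie in $F_C$. They form a finite-index subgroup.

On $W_C\le P\times P^\perp$, define $\tilde\psi(q,c)=(\psi(q),c)$. This multiplies each element by an element of $F_C$, so it is an automorphism of $W_C$. On $E_i$ it is conjugation by $u_i$. Extend it to the graph of groups by the identity on the other vertex groups, multiplying the edge letters by the $u_i$.

The image of a fixed element of $G$ is then a product of boundedly many fixed elements and elements of $F_C$. For $v\notin\Gamma_C$, the group $F_C$ fixes a point of $T_v$, which gives boundedness. ∎

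The induction requires a slight enlargement of the class of groups $\mathrm{Out}(G;\mathcal H^t)$.

**Definition.** A *constraint* is a finite family $\mathcal H$ of finitely generated subgroups, with a choice of $H^\flat\in\{H,[H,H]\}$ for each $H\in\mathcal H$, satisfying condition $(*)$ below. We write $O(\mathcal H)$ for the group of classes in $\mathrm{Out}^0(G)$ that are inner on every $H^\flat$.

> $(*)$ The group $O(\mathcal H)$ preserves the conjugacy class of each $H\in\mathcal H$. For each $v$, either $O(\mathcal H)$ is $v$-bounded on $H$, or $H$ lies in an isolated member of $\mathcal D_v$.

The condition is automatic when $H^\flat=H$. Let $\hat O(\mathcal H)\le\mathrm{Out}^0(G)$ be the subgroup preserving the conjugacy class of each $H\in\mathcal H$.

**In §§5–10 we fix a constraint $\mathcal H$ and write $O=O(\mathcal H)$ and $\hat O=\hat O(\mathcal H)$. Apart from the $T_v$, all simplicial $G$-trees are relative to $\mathcal H$.** We often denote an outer class by one of its representatives.

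## 5. The quotient attached to a level

A *lower set* is a conjugation-invariant subset $\mathcal U\subseteq\mathcal C_v$ closed under passing to smaller levels. By Lemma 4.1 and (T1), there is a maximal tree $T_{\mathcal U}$ over $\mathcal U$. The *level* of an edge $e$ is $C(G_e)$.

If $\mathcal U'\subseteq\mathcal U$ is a lower set, collapsing the edges with level outside $\mathcal U'$ gives a maximal tree over $\mathcal U'$. Indeed, any equivariant map to a tree over $\mathcal U'$ is constant on those edges.

Let $C$ be maximal in $\mathcal U$, and write $W,Q,F,U$ for $W_C,Q_C,F_C,U_C$. Call $E\le C$ *full* if $C(E)=C$. Let $Y_C\subseteq T_{\mathcal U}$ be the union of the fixed sets of the full subgroups.

Each of these fixed sets contains $\mathrm{Fix}(C)$, so $Y_C$ is a subtree. By maximality of $C$, its edges are exactly the edges of level $C$. Thus $W$ acts cocompactly on it. Let $T_{\mathcal U}^*$ be obtained by coning off $Y_{C'}$ for all conjugates $C'$ of $C$. The cone point $w$ of $Y_C$ has stabiliser $W$.

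Call a vertex $x\in Y_C$ *essential* if $G_x\not\le C$, and then call $G_x$ a *block*. A block fixes no edge. Hence the blocks are precisely the maximal elliptic subgroups $X$ such that $X\cap C$ is full and $X\not\le C$. Let $\Omega_C$ be the set of $C$-conjugacy classes of blocks. It is a $Q$-set with finitely many orbits.

The set $\Omega_C$ does not depend on $\mathcal U$ or on $v$. To see this, let $\mathcal U_C$ be the set of levels conjugate into $C$. The collapse $T_{\mathcal U}\to T_{\mathcal U_C}$ identifies the two copies of $Y_C$. No edge at an inessential vertex is collapsed, so essential vertices correspond. Thus inclusion gives a bijection from blocks for $\mathcal U$ to blocks for $\mathcal U_C$, and it does not change $W\cap X$.

The quotient $Y_C/C$ is a $Q$-tree with trivial edge stabilisers. It gives a decomposition
$$Q=L_1*\dots*L_k*\mathbb F_r,$$
where the $L_i$ represent the nontrivial images of the groups $W\cap X$. As a $Q$-set, $\Omega_C$ is the union of the sets $Q/L_i$ and some number $m$ of free orbits. The $L_i$ are convex-cocompact. Indeed, $Q$ is hyperbolic relative to them, and peripheral subgroups of a cocompactly cubulated relatively hyperbolic group have cocompact convex cores [SW].

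Let $\mathfrak G_C$ be the group of pairs $(\psi,\sigma)$, where $\psi\in\mathrm{Aut}(Q)$ and $\sigma$ is a $\psi$-equivariant permutation of $\Omega_C$, modulo the pairs induced by $Q$. Choosing representatives that preserve $C$ defines
$$\pi_C:\hat O\to\mathfrak G_C.$$

The finite-index subgroup $\mathfrak G_C^0$ preserving each orbit in $\Omega_C$ maps to $\prod_i\mathrm{Out}(L_i)$. Let $\mathfrak M_C$ be the kernel. Since $Q$ has trivial centre and the $L_i$ are self-normalising, there is an exact sequence
$$1\to Q^m\to\mathfrak M_C\to\mathrm{Out}(Q;\{L_1,\dots,L_k\}^t)\to1.\tag{5.1}$$

Apply Lemma 4.3 to $T_{\mathcal U_C}^*$. The group of tuples maps onto $\mathfrak M_C$. After passing to finite index, we obtain a subgroup $M_C\le O$ with three properties:

- $\pi_C(M_C)$ is a finite-index subgroup of $\mathfrak M_C$;
- $M_C$ is inner on every subgroup elliptic in $T_{\mathcal U_C}$;
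- $M_C$ is $v$-bounded on $G$ for $v\notin\Gamma_C$.

For a block $X$, define $\tau(X)\subseteq T_v$ to be $\mathrm{Min}(X)$ if $X$ is non-elliptic, and $\mathrm{Fix}(X)$ otherwise. Since $X$ fixes a unique vertex of $T_{\mathcal U}$, we have $Z_G(X)\le X$. So in the second case $\tau(X)$ is finite, by (S5).

A point moved at most $B$ by a finite generating set of $X$ is within $2B$ of $\tau(X)$. In the non-elliptic case, this is because some generator or product of two generators is loxodromic.

**Lemma 5.1.** *The projection $\Pi_X$ of $\tau(X)$ to $U$ is $(W\cap X)$-cocompact.*

*Proof.* The projection is a point or equals $\tau(X)\cap U$. Apply Lemma 4.2 to $T_{\mathcal U}^*$, with $\tau(w)=U$. The edges of $\tau(X)\cap U$ lie in $\nu([w,x])$, where $X=G_x$. The stabiliser of $[w,x]$ is $W\cap X$. ∎

**Proposition 5.2.** *If $C$ is not conjugate into $C'$, then $\pi_C(M_{C'})$ is finite.*

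*Proof.* Suppose first that some $v$ lies in $\Gamma_C\cap\Gamma_{C'}$. Then $C$ is maximal in the lower set $\mathcal U=\mathcal U_C\cup\mathcal U_{C'}$. Full subgroups of $C$ fix no edge of $T_{\mathcal U_{C'}}$, so they all fix the same unique vertex $y$. Therefore $W$ fixes $y$. So does every block for $\mathcal U$, since it is elliptic and contains a full subgroup. As $M_{C'}$ is inner on $G_y$, its image under $\pi_C$ is trivial.

Now suppose that $\Gamma_C\cap\Gamma_{C'}=\emptyset$. Then $M_{C'}$ is $v$-bounded on $G$ for all $v\in\Gamma_C$. By Lemma 2.1 its image in $\mathrm{Out}(Q)$ is finite. It suffices to consider representatives $\varphi$ that induce the identity on $Q$ and preserve each orbit in $\Omega_C$. They fix the points with nontrivial stabiliser.

Let $X$ represent a free orbit, and write $\varphi(X)=zXz^{-1}$ with $z\in W$. Fix $v\in\Gamma_C$ and $o\in U$. Choose $p\in T_v$ moved a uniformly bounded distance by the $\varphi$-images of the generators of $G$.

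The point $p$ is close to the axes of two fixed independent loxodromics of $F$, since $\varphi$ does not change these axes. So $p$ is close to $o$. It is also close to $z\tau(X)$. Thus $o$ is close to $z\Pi_X$. Since $W\cap X\le C$, Lemma 5.1 shows that $\Pi_X$ is finite. Hence $d(o,zo)$ is bounded.

This holds for all $v\in\Gamma_C$, and $Q$ acts properly on the product of these trees. So there are finitely many possibilities for the image of $z$ in $Q$. ∎

## 6. Surfaces

Fix a level $C$. By (T1), there is a maximal tree $S$ over the conjugates of $W$, relative to $W$ (and to $\mathcal H$).

Let $\mathcal P$ be the family of images in $Q$ of the groups $W\cap X$, where $X$ is either an $S$-elliptic subgroup not contained in $W$, or a conjugate of a member of $\mathcal H$. This family is invariant under representatives of $\hat O$ that preserve $C$.

If $W$ is not a maximal elliptic subgroup of $S$, then $Q\in\mathcal P$. Otherwise $W=G_w$ for some vertex $w$. We may then assume that no neighbour of $w$ has stabiliser contained in $W$. Indeed, such a neighbour is not in $Gw$, by (S3) and $N_G(W)=W$. So the orbit of the connecting edge can be collapsed without changing the elliptic subgroups.

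After this normalisation, $\mathcal P$ has a finite subfamily of finitely generated groups into which every member is conjugate. It comes from the edges at $w$ and the conjugates of members of $\mathcal H$ that fix only $w$.

Let $R$ be a JSJ tree of $Q$ over cyclic (possibly trivial) subgroups, relative to $\mathcal P$. We use the classical description [GL4, Theorem 6.5 and §5.1]. Each vertex group is of one of three kinds:

- elliptic in all cyclic splittings relative to $\mathcal P$;
- isomorphic to $\mathbb Z^2$;
- the fundamental group $\Sigma$ of a compact hyperbolic surface, whose subgroups elliptic in all those splittings are exactly the trivial and peripheral ones.

In the last case, members of $\mathcal P$ meet $\Sigma$ in trivial or peripheral subgroups. The action of $\Sigma$ on any cyclic splitting relative to $\mathcal P$ is elliptic or dual to a family of disjoint simple closed curves.

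Call the groups of the third kind, for all levels $C$, the *$\mathcal H$-surfaces*. They fall into finitely many conjugacy classes, which $\hat O$ permutes. The stabiliser of the class of $\Sigma$ maps to the mapping class group $\mathrm{Mod}(\Sigma)\le\mathrm{Out}(\Sigma)$.

**Proposition 6.1.** *Let $\Sigma\le Q_C$ be an $\mathcal H$-surface, with preimage $\tilde\Sigma\le W$. Put $H=\tilde\Sigma\cap Z_G(C)$ and $H^\flat=[H,H]$. The stabiliser in $O$ of the class of $\Sigma$ maps onto a finite-index subgroup of $\mathrm{Mod}(\Sigma)$. The family $\mathcal H\cup\{H\}$ is a constraint, and $O(\mathcal H\cup\{H\})$ is the kernel of this map.*

*Proof.* A homeomorphism that is the identity on the boundary extends to an automorphism of $Q$ that is inner on every member of $\mathcal P$. Apply Lemma 4.3 to $S$, including among the $E_i$ representatives of the conjugates of members of $\mathcal H$ that fix only $w$. This proves the first assertion.

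The group $H$ is a central extension, with kernel $Z(C)$, of a finite-index normal subgroup of $\Sigma$. So $H$ is finitely generated, and $H^\flat$ maps onto a non-cyclic normal subgroup of $\Sigma$. Hence $H^\flat$ fixes no edge of $S$ or of $R$. Its centraliser therefore lies in $\tilde\Sigma$ and has trivial image in $\Sigma$. Thus $Z_G(H^\flat)=C$. Likewise, the image of $H^\flat$ has trivial centraliser in $Q$.

It follows that an automorphism $\varphi$ fixing $H^\flat$ pointwise preserves $C$ and induces the identity on $\Sigma$. Conversely, if $\varphi$ has these two properties, then $\varphi(h)\in hZ(C)$ for all $h\in H$, so $\varphi$ fixes $H^\flat$ pointwise. This identifies the kernel.

The formula $\varphi(h)\in hZ(C)$ also shows that the kernel preserves the class of $H$, and is $v$-bounded on $H$ unless $v$ lies in the support of $Z(C)$. In that case $H$ centralises an irreducible element of $Z(C)$ involving $v$, which is isolated by Lemma 3.2. So $(*)$ holds. ∎

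**For the rest of §6, and in §§7–10, we assume:**

> **(NS)** Every $\mathcal H$-surface has finite mapping class group.

Such surfaces have only finitely many isotopy classes of simple closed curves.

Let $\mathcal R_v\subseteq\mathcal D_v$ consist of the isolated members, together with those $D$ for which some tree over the conjugates of $D$ is not dominated by $T_{\mathcal C_v}$. This family is $O$-invariant.

**Proposition 6.2.** *The family $\mathcal R_v$ is finite up to conjugacy, and its members are elliptic in $T_{\mathcal C_v}$.*

*Proof.* Isolated members are covered by Lemmas 3.2 and 4.1. Let $D\in\mathcal R_v$ be non-isolated, with level $C\lhd D$. Let $T$ be a tree over its conjugates that is not dominated by $T_{\mathcal C_v}$.

If $D$ were not elliptic in $T_{\mathcal C_v}$, all its elliptic subgroups would lie in $C$. By Lemma 4.1 and (T2), there would then be a refinement of $T_{\mathcal C_v}$ that dominates $T$ and is over $\mathcal C_v$. This contradicts the choice of $T$.

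For finiteness, we may fix $C$.

*Claim.* The tree $T$ is dominated by a tree $\hat S$ whose edge groups belong to a finite list of conjugacy classes, independent of $D$ and $T$.

If $W$ is elliptic in $T$, take $\hat S=S$. Otherwise consider $\mathrm{Fix}(C)\subseteq T$. The only conjugate of $C$ contained in $D$ is $C$ itself. Hence the fixed sets of distinct conjugates of $C$ share no edge, and the stabiliser of an edge of $\mathrm{Fix}(C)$ lies in a $W$-conjugate of $D$.

Coning off these fixed sets gives a tree $T^*$ over the conjugates of $W$, in which $W$ fixes only its cone point. So $S$ dominates $T^*$, and $W$ is a maximal elliptic subgroup of $S$.

If $X\not\le W$ is elliptic in $S$, then $W\cap X$ fixes an edge of $T^*$ at the cone point, and so is elliptic in $T$. Thus $\mathrm{Fix}(C)$ is a $Q$-tree with cyclic edge groups, relative to $\mathcal P$.

The stabiliser of a vertex of $S$ outside $Gw$ is elliptic in $T^*$, so it is elliptic in $T$ or lies in a conjugate of $W$. In the latter case it fixes an edge at a translate of $w$, and is again elliptic in $T$.

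Write $D=Z_G(z)$. An element of $F$ commuting with a nontrivial element of $D/C$ commutes with $z$. So no subgroup $\mathbb Z^2\le Q$ meets a conjugate of $D/C$ nontrivially. Such subgroups therefore act on $\mathrm{Fix}(C)$ with trivial edge stabilisers, and are elliptic.

Consequently, refining $R$ along simple closed curves gives a $Q$-tree that dominates $\mathrm{Fix}(C)$ and is relative to $\mathcal P$. Blow up $w\in S$ to this tree. The result $\hat S$ dominates $T$, and (NS) gives the finite list. This proves the claim.

Take an equivariant map $\hat S\to T$. Some edge on which it is not constant has a stabiliser that is not low, since otherwise $T_{\mathcal C_v}$ would dominate $T$. This stabiliser is conjugate into $D$. By Lemma 3.3 it determines the conjugacy class of $D$. ∎

## 7. Rigidity

Fix $v$. By (T1) and Lemma 4.1, there is a maximal tree $J$ over $\mathcal C_v\cup\mathcal R_v$ relative to $\mathcal R_v$. By Proposition 6.2 it dominates $T_{\mathcal C_v}$. Collapsing its edges with non-low stabiliser gives a maximal tree over $\mathcal C_v$. We take all the $T_{\mathcal U}$ to be collapses of $J$.

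Enlarge $\mathcal R_v$ to a family $\mathcal R_v^+$ by adding every $D\in\mathcal D_v$ that contains a non-low subgroup of either of the following forms:

- a vertex group of $J$;
- a group $W_C\cap X$, where $C\in\mathcal C_v$ and $X$ is a block for $C$.

By Lemma 3.3, $\mathcal R_v^+$ is finite up to conjugacy. It is $O$-invariant, because a vertex group that lies in no member of $\mathcal C_v\cup\mathcal R_v$ is a maximal elliptic subgroup.

Let $\mathcal L_v$ be the set of lines in $T_v$ preserved by lineal members of $\mathcal R_v^+$. By (S2), distinct lines in $\mathcal L_v$ have uniformly bounded overlap.

For vertices $x,y\in T_v$, let $\hat d(x,y)$ be the least number of pieces in a subdivision of $[x,y]$ into edges and segments of lines in $\mathcal L_v$. This is a $G$-invariant graph metric. It is monotone under inclusion of segments, and
$$\hat d(x,y)+\hat d(y,z)\le\hat d(x,z)+1\qquad\text{for }y\in[x,z].$$
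In particular it is hyperbolic. Monotonicity gives:

> **(7.1)** If $\hat d(p,gp)\le B$, then $\hat d(p,\mathrm{Min}(g))\le B$, and $\hat d(q,gq)\le2B$ for all $q\in\mathrm{Min}(g)$.

**Lemma 7.1.** *If $E\le G$ is elliptic on $T_v$ and is not low, then $\mathrm{Fix}(E)$ has $\hat d$-diameter at most $2\kappa+1$.*

*Proof.* The group $Z_G(E)$ is elliptic or lineal. By (S5), $\mathrm{Fix}(E)$ lies within $\kappa$ of a point or of the axis of an irreducible $a\in Z_G(E)$. In the latter case $E\le a^\perp$, so $Z_G(a^\perp)\le Z_G(E)\le Z_G(a)$. Thus $a$ is isolated and its axis belongs to $\mathcal L_v$. ∎

Let $K\le G$ have a fixed finite generating set. A *$B$-centre* for $(K,\varphi)$ is a vertex $p\in T_v$ with $\hat d(p,\varphi(s)p)\le B$ for every generator $s$. A subgroup $\Phi\le O$ is *$v$-tame on* $K$ if, for some $B$, every $\varphi\in\Phi$ admits a $B$-centre.

**Theorem 7.2.** *Let $V$ be a vertex group of $J$.*

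1. *$O$ is $v$-tame on $V$.*
2. *If $V$ lies in no member of $\mathcal D_v$, then $O$ is $v$-bounded on $V$.*

*Proof.* If $V$ is low, every $\varphi(V)$ is elliptic. If $V$ is not low but lies in some $D\in\mathcal D_v$, then $D\in\mathcal R_v^+$. So every $\varphi(V)$ is elliptic or preserves a line in $\mathcal L_v$, and (1) holds.

Assume from now on that $V$ lies in no member of $\mathcal C_v\cup\mathcal D_v$. Then $V$ is a maximal elliptic subgroup of $J$, and its conjugacy class has finite $O$-orbit.

Let $\mathcal K$ consist of the incident edge groups, and the conjugates of members of $\mathcal H\cup\mathcal R_v$ that fix only the vertex of $V$. This family is finite up to $V$-conjugacy and consists of finitely generated groups. By $(*)$, for each $K\in\mathcal K$, either $O$ is $v$-bounded on $K$, or every $\varphi(K)$ is elliptic or preserves a line in $\mathcal L_v$. Moreover:

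> **(7.2)** $V$ has no nontrivial splitting relative to $\mathcal K$ over a subgroup of a member of $\mathcal C_v\cup\mathcal D_v$.

Indeed, blowing up $J$ and collapsing the old edges would give a one-edge splitting of $G$, relative to $\mathcal H\cup\mathcal R_v$, in which $V$ is not elliptic. This splitting is not dominated by $T_{\mathcal C_v}$. So its edge group lies in a member of $\mathcal C_v\cup\mathcal R_v$, contradicting the maximality of $J$.

**Proof of (1).** Suppose that $\varphi_n\in O$ and
$$\mu_n=\min_p\max_s\hat d(p,\varphi_n(s)p)\to\infty,$$
where $s$ ranges over generators of $V$. We may assume that all $\varphi_n(V)$ equal one vertex group $V'$, and that the minimum is attained at $p_n\in\mathrm{Min}(V')$.

Fix a non-principal ultrafilter. Statements about $n$ will hold almost surely. The ultralimit $T_\infty$ of $(\mathrm{Min}(V'),\hat d/\mu_n,p_n)$ is an $\mathbb R$-tree on which $V$ acts without a fixed point. Every element of every member of $\mathcal K$ is elliptic, so the members of $\mathcal K$ are elliptic.

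Let $\beta\subseteq T_\infty$ be an arc, with pointwise stabiliser $V_\beta$, and approximate it by segments $\beta_n$. If $k\in V_\beta$, then by (7.1) the set $\mathrm{Min}(\varphi_n(k))$ contains $\beta_n$, apart from ends of $\hat d$-length $o(\mu_n)$. There are two cases.

*Case (i): $\varphi_n(k)$ is loxodromic for some $k\in V_\beta$.* Let $\alpha_n$ be its axis. Suppose that $k'\in V$ fixes a subarc of $\beta$. Then $\mathrm{Min}(\varphi_n(k'))\cap\alpha_n$ contains a segment of $\hat d$-length comparable to $\mu_n$. Each period of either element has $\hat d$-length $o(\mu_n)$, so this segment contains arbitrarily many periods. By (S2), $\varphi_n(k')$ preserves $\alpha_n$. By (7.1), $k'$ fixes all of $\beta$. Thus $\beta$ is stable.

The groups $\varphi_n^{-1}(\mathrm{Stab}(\alpha_n))\in\mathcal D_v$ all contain the non-low group $\langle k\rangle$. By Lemma 3.3 they coincide. So $V_\beta$ lies in a member of $\mathcal D_v$.

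*Case (ii): $\varphi_n(k)$ is elliptic for every $k\in V_\beta$.* Choose a finitely generated $E\le V_\beta$ with $Z_G(E)=Z_G(V_\beta)$. Then $\varphi_n(E)$ fixes $\beta_n$ apart from short ends. By Lemma 7.1, $E$ is low. Put $C=C(E)$. As $C$ is a centraliser, $V_\beta\le C$. By Lemma 3.1, $\varphi_n(C)$ also fixes $\beta_n$ apart from short ends.

We claim that $C\le V$. Apply Lemma 4.2 to $J$, assigning $\mathrm{Min}(V')$ to the vertex of $V'$. Each edge group of $J$ is elliptic on $T_v$ or preserves a line in $\mathcal L_v$. So the sets $\nu(e)$ have uniformly bounded $\hat d$-diameter. If $\varphi_n(C)\not\le V'$, some edge $e$ separates the vertex of $V'$ from the fixed set of $\varphi_n(C)$ in $J$. Then $\nu(e)$ contains the long middle part of $\beta_n$, a contradiction. Hence $C\le V$, and $V_\beta=C$.

By the two cases and (S3), stabilisers of nested arcs satisfy the ascending chain condition. Stabilisers of unstable arcs are finitely generated, and are not conjugate to proper subgroups of themselves. These are the hypotheses of [Gu, Theorem 5.1], which we apply to the minimal subtree of $T_\infty$. It gives one of two conclusions:

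- $V$ splits relative to $\mathcal K$ over the pointwise stabiliser of an arc or a tripod;
- the tree is a graph of actions whose vertex actions are simplicial, axial, or dual (modulo their kernel) to arational foliations on 2-orbifolds.

In the second case, use an edge of a simplicial piece or an essential curve in an orbifold. If all nondegenerate pieces are axial, use the skeleton of the graph of actions. In every case we obtain a subgroup $E\le V$ such that either $V=E$, or $V$ splits relative to $\mathcal K$ over a subgroup of $E$. Moreover, $E$ is of one of two kinds:

- it fixes an arc;
- it contains a hyperbolic element and has a normal subgroup $N$ fixing an arc, with $E/N$ virtually abelian.

In the first case, $E$ lies in a member of $\mathcal C_v\cup\mathcal D_v$. In the second, $\varphi_n(N)$ is not of general type, so neither is $\varphi_n(E)$. As $\varphi_n(E)$ contains a loxodromic element, it is lineal, and $E$ lies in a member of $\mathcal D_v$. This contradicts (7.2) or our assumption on $V$.

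**Proof of (2).** If (2) fails, form the analogous limit using the ordinary metric of $T_v$. Let $T_\infty$ be its minimal subtree.

By (1) and (7.1), for each $g\in V$ a period of $\varphi_n(g)$ is covered by boundedly many edges and lines in $\mathcal L_v$. So each arc of $T_\infty$ is covered by finitely many limits of sequences $\alpha_n\in\mathcal L_v$. If two such limits share an arc, the sequences agree almost surely, by the bound on overlaps. Their nondegenerate intersections with $T_\infty$ therefore form a transverse covering in the sense of [Gu, §1].

Let $E$ be the stabiliser of a member of this covering. Every finitely generated subgroup of $E$ lies in some $\varphi_n^{-1}(\mathrm{Stab}(\alpha_n))$. These groups are centralisers. Choosing a finitely generated subgroup with the same centraliser as $E$, we see that $E$ lies in a member of $\mathcal D_v$.

Each $K\in\mathcal K$ fixes a point of $T_\infty$ or preserves a member of the covering. The group $V$ does neither. So the skeleton of the covering contradicts (7.2). ∎

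## 8. Gluing

**Proposition 8.1.** *Let $\mathcal U\subseteq\mathcal C_v$ be a lower set and $\Phi\le O$ a subgroup. Suppose that $\pi_C(\Phi)=1$ for all $C\in\mathcal C_v\setminus\mathcal U$. Then $\Phi$ is $v$-tame on every vertex group of $T_{\mathcal U}$.*

*Proof.* Here "close" means at $\hat d$-distance bounded independently of $\varphi\in\Phi$. Call an edge $[x,y]$ of a $G$-tree *pinned* if, for each $B$, every $B$-centre for $(G_x,\varphi)$ is close to every $B$-centre for $(G_y,\varphi)$.

We use the following principle. Suppose that $V$ acts cocompactly on a tree whose edges are pinned, and that $\Phi$ is tame on the vertex groups. Then $\Phi$ is tame on $V$.

To see this, we may assume that the tree has an edge. Take a finite subtree $\Delta$ containing a fundamental domain. All centres for the vertex groups of $\Delta$ are close to one another. The group $V$ is generated by these vertex groups and finitely many elements $g$ sending a vertex $x\in\Delta$ into $\Delta$. The element $\varphi(g)$ sends a centre for $G_x$ to a centre for $G_{gx}$, with a controlled change of constant. So any of these centres is a centre for $V$.

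*The case $\mathcal U=\mathcal C_v$.* By Theorem 7.2 and the principle, it suffices to show that an edge of $J$ with non-low stabiliser $E$ is pinned. Centres for both endpoints are centres for $E$, after a change of constant. If $\varphi(E)$ is elliptic, they are close to $\mathrm{Fix}(\varphi(E))$, and Lemma 7.1 applies. Otherwise they are close to the line of $\varphi(E)$. This line belongs to $\mathcal L_v$, so it has $\hat d$-diameter $1$.

*The inductive step.* Let $C$ be maximal in $\mathcal U$. Assume that $\Phi$ is tame on the vertex groups of $T_{\mathcal U}$ and that $\pi_C(\Phi)=1$. We prove tameness after the edges whose level is conjugate to $C$ are collapsed.

Apply the principle to the components of the union of the cone edges in $T_{\mathcal U}^*$. An inessential vertex of $Y_C$ lies in no other $Y_{gCg^{-1}}$. So it is a leaf of its component and can be deleted. It remains to show that $\Phi$ is tame on $W$, and that $[w,x]$ is pinned for each essential $x\in Y_C$.

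Put $X=G_x$ and fix $o\in U$. Changing $\varphi$ by an inner automorphism translates all centres together. Since $\pi_C(\varphi)=1$, we may assume that $\varphi$ preserves $C$ and $X$ and induces the identity on $Q$. Then $\varphi(g)$ and $g$ act identically on $U$ for all $g\in W$.

Thus $o$ is a centre for $W$. Every centre for $W$ is close to the axes of two fixed independent loxodromics of $F$, and hence close to $o$.

Let $p$ be a centre for $X$. By (7.1), it is close to $\tau(X)$. Choose a finitely generated full subgroup $E\le X\cap C$. Then $\varphi(E)$ is full and $p$ is close to its fixed set. By Lemma 3.1, $p$ is close to $U$. Being close to both subtrees, $p$ is close to $\Pi_X$. We now use Lemma 5.1.

- If $W\cap X$ is elliptic, then $\Pi_X$ is bounded.
- If $W\cap X$ is lineal, its line belongs to $\mathcal L_v$ by the definition of $\mathcal R_v^+$. So $\Pi_X$ has finite $\hat d$-diameter.
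- If $W\cap X$ is of general type, then $p$ is close to the axes of two fixed independent loxodromics in it.

In each case $p$ is close to $o$, so the edge is pinned. ∎

## 9. Tame groups are virtually polycyclic

**Lemma 9.1.** *For every $B$ there is $B'$ with the following property. Let $x,y\in\mathcal X$ be vertices whose segment in each $T_v$ is covered by at most $B$ edges and lines of $\mathcal L_v$. Then some geodesic from $x$ to $y$ is a concatenation of at most $B'$ pieces. Each piece is an edge, or runs from a vertex $z$ to $z\hat a^n$. In the latter case $\hat a$ belongs to a fixed finite set of cyclically reduced words, and $a=z\hat az^{-1}$ is an irreducible element of $G$ with $Z_G(a)\in\bigcup_v\mathcal R_v^+$.*

*Proof.* Induct on the total number of lines used. Let $\alpha\in\mathcal L_v$ be one of them. It is the axis of an irreducible $a\in G$, which we choose from finitely many conjugacy classes. Let $\sigma_\infty\subseteq\mathcal X$ be an axis of $a$ spelling the powers of a cyclically reduced word $\hat a$. Since the support of $a$ is not a join, hyperplanes crossing $\sigma_\infty$ sufficiently far apart are disjoint.

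Let $\varepsilon,\varepsilon'$ be the first and last edges of $\alpha$ separating $x$ from $y$, viewed as hyperplanes. Take the part of $\sigma_\infty$ between them. Trim it by a bounded amount to a segment $\sigma$ consisting of whole periods, all of whose hyperplanes separate $\varepsilon$ from $\varepsilon'$. If nothing remains, $\alpha$ can be replaced by boundedly many edges.

The hyperplanes separating $x$ from $y$ are partially ordered by nesting, and geodesics correspond to linear extensions of this order. The hyperplanes crossed by $\sigma$ form an order-convex subset. So some geodesic from $x$ to $y$ crosses them consecutively, in the order given by $\sigma$.

This subpath runs from some $z$ to $z\hat a^n$. The element of $A$ taking $\sigma$ to it preserves every hyperplane crossed by $\sigma$. It therefore commutes with $a$ [F1, Lemma 3.4], and $z\hat az^{-1}=a$. On each of the two remaining subpaths, $\alpha$ can be replaced by boundedly many edges. Apply the inductive hypothesis to them. ∎

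**Proposition 9.2.** *Let $\Phi\le O$ fix the conjugacy class of every isolated element. Suppose that one of the following holds.*

1. *$K=G$, and $\Phi$ is $v$-tame on $G$ for every $v$.*
2. *$K\le Q_C$ is the image of $W_C\cap X$ for a block $X$, and $\pi_C(\Phi)\le\mathfrak G_C^0$. For every $v\in\Gamma_C$, the group $\Phi$ is $v$-tame on some finitely generated group containing $W_C\cap X$.*

*Then the image of $\Phi$ in $\mathrm{Out}(K)$ is virtually polycyclic.*

*Proof.* Write $\bar\varphi$ for an automorphism of $K$ induced by $\varphi$. In both cases $K$ is convex-cocompact in $A$.

*Step 1: finitely many patterns.* Fix $g\in K$. Take $x$ on an axis of $\bar\varphi(g)$ in a $K$-cocompact convex subcomplex, and put $y=\bar\varphi(g)x$. By tameness and (7.1), Lemma 9.1 applies with $B$ independent of $\varphi$.

If a piece from $z$ to $z\hat a^n$ is long, then two vertices $z\hat a^i$ and $z\hat a^j$ with bounded $i<j$ lie in the same $K$-orbit. So a bounded power of $z\hat az^{-1}$ lies in $K$. Translating the endpoints of the pieces into a finite fundamental domain gives the following.

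> There is a finite set $\mathcal S\subseteq K\cap G$ of irreducible elements, with centralisers in $\bigcup_v\mathcal R_v^+$, such that for each $g\in K$ there are finitely many *patterns*
> $$p(\mathbf n)=k_0a_1^{n_1}k_1\cdots a_s^{n_s}k_s\qquad(k_i\in K,\ a_i\in\mathcal S)$$
> for which every $\bar\varphi(g)$ is $K$-conjugate to some $p(\mathbf n)$ with $\mathbf n\in\mathbb Z^s$.

*Step 2: the action on homology.* Pass to finite index so that $\Phi$ preserves the conjugacy class of $Z_G(a)$ for each $a\in\mathcal S$.

Let $\mathfrak a_0\subseteq H_1(K;\mathbb Q)$ be spanned by the isolated elements of $K\cap G$. Let $\mathfrak a$ be spanned by $\mathfrak a_0$ and the elements of $K$ that are $G$-conjugate to nonzero powers of elements of $\mathcal S$. We show that these subspaces are invariant, and that $\Phi$ acts through finite groups on
$$\mathfrak a_0,\qquad\mathfrak a/\mathfrak a_0,\qquad H_1(K;\mathbb Q)/\mathfrak a.$$
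Recall that $K$ has finitely many conjugacy classes of any given length.

If $b\in K\cap G$ is isolated, then $\varphi(b)$ is conjugate to $b$. It has the same support, so $\bar\varphi(b)=\varphi(b)$. This handles $\mathfrak a_0$.

Let $a$ be a non-isolated element in the spanning set of $\mathfrak a$. An automorphism in $\mathrm{Aut}^0(G)$ preserving $Z_G(a)$ preserves the level $a^\perp$ and acts by $\pm1$ on the quotient. So $\varphi(a)$ is conjugate to $a^{\pm1}c$ with $c\in Z(a^\perp)$.

By (S1) and Lemma 3.2, there is an integer $q\ge1$ independent of $\varphi$ such that $\bar\varphi(a)^q$ is a product of isolated elements of $K\cap G$ and one element of $K$ that is $G$-conjugate to $a^{\pm q}$. In case (2), we use here that projecting to $Q_C$ simply deletes some components. This handles $\mathfrak a/\mathfrak a_0$. Step 1 handles the last quotient.

Thus $\Phi$ acts virtually unipotently on $H_1(K;\mathbb Q)$, and its image in $\mathrm{Aut}(H_1(K;\mathbb Z))$ is virtually polycyclic. For a finitely generated nilpotent group, the automorphisms trivial on the abelianisation form a finitely generated nilpotent group. Hence $\Phi$ has virtually polycyclic image in $\mathrm{Out}(K/\gamma_jK)$ for every term $\gamma_jK$ of the lower central series.

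*Step 3: one nilpotent quotient suffices.* Let $\chi(h)$ be the characteristic polynomial of $\rho(h)$, with $\rho$ as in Lemma 2.2. Since $\rho\equiv1\pmod t$, we have
$$\rho(\gamma_jK)\equiv1\pmod{t^j},\qquad\rho(a)^n=\sum_{i\ge0}\binom ni(\rho(a)-1)^i.$$
So, for each pattern $p$, the coefficient of each power of $t$ in $\chi(p(\mathbf n))$ depends polynomially on $\mathbf n$. By Hilbert's basis theorem, there is $j$ such that
$$\chi(p(\mathbf n))\equiv\chi(g)\pmod{t^j}\quad\Longrightarrow\quad\chi(p(\mathbf n))=\chi(g).$$
Choose one $j$ that works for all patterns of all generators of $K$ and all products of two generators.

If $\bar\varphi$ is inner on $K/\gamma_jK$, then $\chi(\bar\varphi(g))=\chi(g)$ for these elements $g$. By Lemmas 2.2 and 2.1, there are only finitely many such classes in $\mathrm{Out}(K)$. So the image of $\Phi$ in $\mathrm{Out}(K)$ has a finite normal subgroup with virtually polycyclic quotient. It is therefore virtually polycyclic. ∎

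## 10. Centres

Let $D$ be an isolated line group, with centre $\Lambda$. The normalisers of $D$ and of $\Lambda$ preserve the line of $D$, so both equal $D$. We obtain a homomorphism $\mathrm{Out}^0(G)\to\mathrm{GL}(\Lambda)$. Its kernel consists of the classes that are inner on $\Lambda$.

**Lemma 10.1.** *Let $D\in\mathcal D_v$ be isolated. Either $O$ is $v$-bounded on $D$, or $D$ is a vertex group of a $G$-tree such that $O$ is $v$-bounded on all the incident edge groups.*

*Proof.* Let $z$ be a vertex of $J$ fixed by $D$. If $G_z\neq D$, then $G_z$ lies in no member of $\mathcal D_v$ by Lemma 3.3, and Theorem 7.2(2) applies.

Otherwise, let $J_D$ be the largest subtree containing $z$ whose vertex groups lie in $D$ and whose edge groups are not low. By Lemma 3.3, its stabiliser is $D$ and its distinct translates are disjoint. Collapse them.

An edge leaving $J_D$ either has low stabiliser, or ends at a vertex group not contained in $D$. In the latter case that vertex group lies in no member of $\mathcal D_v$, again by Lemma 3.3. So Theorem 7.2(2) applies. ∎

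**Proposition 10.2.** *Let $D$ be maximal among the isolated line groups for which the image $I$ of $O$ in $\mathrm{GL}(\Lambda)$ is infinite. Let $I[3]$ be the intersection of $I$ with the level-$3$ congruence subgroup. Then $I[3]$ maps onto a torsion-free finite-index subgroup of some $\mathrm{GL}_n(\mathbb Z)$, $n\ge0$, with finitely generated torsion-free nilpotent kernel.*

*Proof.* Choose irreducible elements $b_j\in\Lambda$ forming a basis of $\Lambda_{\mathbb Q}$. They are isolated by Lemma 3.2. Let $\Lambda^+$ be the span of those with $Z_G(b_j)\neq D$. It is the sum of the rational centres of the isolated line groups properly containing $D$, so it is invariant.

By maximality, a finite-index subgroup of $O$ fixes the conjugacy classes of these $b_j$. By (S1) and (S2), no other element of $\Lambda$ is conjugate to $b_j$. So $O$ acts on $\Lambda^+$ through a finite group.

Put $\mathfrak b=\Lambda_{\mathbb Q}/\Lambda^+$. Let $\mathfrak b_0\subseteq\mathfrak b$ be the subspace of vectors with finite orbit. Put $\mathfrak v=\mathfrak b/\mathfrak b_0$ and $n=\dim\mathfrak v$.

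By Minkowski's lemma, $I[3]$ acts trivially on $\Lambda^+$ and $\mathfrak b_0$, and has torsion-free image in $\mathrm{GL}(\mathfrak v)$. The kernel is a unipotent group of integer matrices. It remains to show that the image has finite index in the automorphism group of the lattice defined by $\Lambda$ in $\mathfrak v$. We may assume that $n\ge2$.

For each $j$ with $Z_G(b_j)=D$, choose $v_j$ in the support of $b_j$. Let $\lambda_j:D\to\mathbb Z$ measure translation along the axis of $b_j$ in $T_{v_j}$. The $\lambda_j$ give a basis of $\mathfrak b^*$.

Consider the span in $H_1(D;\mathbb Q)$ of the elements on which $O$ is $v_j$-bounded. It is invariant, and the restriction of $\lambda_j$ to it has finite orbit. Choose a finite-index subgroup $O'\le O$ that fixes all these restrictions and acts trivially on $\mathfrak b_0$. Put
$$R_j=\operatorname{span}\{\lambda_j\circ\varphi-\lambda_j:\varphi\in O'\}\subseteq\mathrm{Hom}(D,\mathbb Q).$$
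Each $R_j$ is $O'$-invariant. Its elements induce functionals on $\mathfrak v$, forming a subspace $\bar R_j\subseteq\mathfrak v^*$. The $\bar R_j$ span $\mathfrak v^*$, because the fixed space of $O'$ in $\mathfrak b$ is $\mathfrak b_0$.

If $R_j\ne0$, Lemma 10.1 gives a tree with vertex group $D$. The common kernel of $R_j$ contains the incident edge groups. It also contains $H^\flat$ whenever a conjugate $H$ of a member of $\mathcal H$ lies in $D$. Therefore:

> **(10.1)** If $R_j\neq0$, every automorphism of $D$ fixing the common kernel of $R_j$ pointwise extends to an automorphism of $G$ that is inner on every $H^\flat$.

The group $O'$ has finite index in the group of all classes that are inner on every $H^\flat$.

Choose $j$ with $\bar R_j\ne0$. We claim that $\bar R_j=\mathfrak v^*$. Let $f_0\in R_j$ and $f\in R_i$ be integer-valued, with independent images in $\mathfrak v^*$. Choose $u\in\Lambda$ with $f(u)=0\neq f_0(u)$. By (10.1), for some $q\ge1$ the automorphism $\theta(z)=zu^{qf(z)}$ is induced by $O'$. Then
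$$qf_0(u)f=f_0\circ\theta-f_0\in R_j.$$
This proves the claim.

Choose integer-valued $f_1,\dots,f_n\in R_j$ inducing a basis of $\mathfrak v^*$, and write $\mathbf f=(f_1,\dots,f_n)$. Choose $u_1,\dots,u_n\in\Lambda$ and $q\geq1$ with $f_i(u_k)=q\delta_{ik}$. For an integer matrix $M$ with $1+qM\in\mathrm{GL}_n(\mathbb Z)$, define
$$\theta_M(z)=z\prod_ku_k^{(M\mathbf f(z))_k}.$$
We have $\theta_M\theta_{M'}=\theta_{M+M'+qMM'}$, so these maps form a group of automorphisms of $D$. They extend to $G$ by (10.1), and $\theta_M$ acts on $\mathfrak v$ as $1+qM$. So the image of $O'$ contains a finite-index subgroup of a congruence subgroup, as required. ∎

## 11. Proof of Theorem B

**Lemma 11.1.** *Let $Q=L_1*\dots*L_k*\mathbb F_r$ be non-abelian, with the $L_i$ special. The subgroup of $\mathrm{Out}(Q;\{L_1,\dots,L_k\}^t)$ acting trivially on $H_1(Q;\mathbb Z/3)$ is of type F.*

*Proof.* This is the standard argument of [GL1], also used in [DW]. If $Q=L_1$, the group is trivial. Otherwise it acts with finitely many orbits of simplices on the spine of the deformation space of the free product, which is contractible [GL1, GL2].

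A simplex stabiliser acts trivially on the corresponding quotient graphs. Indeed, it fixes their labelled vertices and acts trivially on their homology modulo $3$. So it is a group of twists $\prod_iL_i^{d_i}/Z(L_i)$, where $d_i\ge1$ and the centre is embedded diagonally. Since $L_i$ and $L_i/Z(L_i)$ are special, this group is of type F.

A group acting cocompactly and without inversions on a contractible complex, with stabilisers of type F, is of type F [Ge, §7.3]. ∎

Now let $\mathcal H_0$ be a finite family of finitely generated subgroups. Regard it as a constraint with $H^\flat=H$. Then $O(\mathcal H_0)$ has finite index in $\mathrm{Out}(G;\mathcal H_0^t)$.

**Step 1: surfaces and centres.** Given a constraint $\mathcal H_i$, proceed as follows.

- If some $\mathcal H_i$-surface has infinite mapping class group, obtain $\mathcal H_{i+1}$ by adding the subgroup in Proposition 6.1.
- Otherwise (NS) holds. If $O(\mathcal H_i)$ has infinite image on the centre of some isolated line group, choose a maximal such group. Obtain $\mathcal H_{i+1}$ by adding its centre $\Lambda$, with $\Lambda^\flat=\Lambda$.

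At each step $O(\mathcal H_{i+1})$ has infinite index in $O(\mathcal H_i)$. By Lemma 2.3 the process stops, at some $\mathcal H_s$. Then (NS) holds for $\mathcal H_s$, and $O(\mathcal H_s)$ acts through a finite group on the centre of every isolated line group.

The group $\hat O(\mathcal H_i)$ permutes the finitely many classes of $\mathcal H_i$-surfaces. By induction, there is a finite-index subgroup $O^*\le O(\mathcal H_0)$ that lies in $\hat O(\mathcal H_s)$ and preserves the class of each surface used. Thus every homomorphism used, to some $\mathrm{Mod}(\Sigma)$ or $\mathrm{GL}(\Lambda)$, is defined on all of $O^*$. Their successive kernels are the groups $O^*\cap O(\mathcal H_i)$. The successive images are described by Propositions 6.1 and 10.2.

From now on, $\pi_C$ and $M_C$ refer to the constraint $\mathcal H_s$. Shrink $O^*$ so that $\pi_C(O^*)\le\mathfrak G_C^0$ for all $C$, and so that $O^*$ acts trivially modulo $3$ on the centre of every isolated line group. Then
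$$\Phi_0=O^*\cap O(\mathcal H_s)$$
acts trivially on these centres. So it fixes the conjugacy class of every isolated element.

**Step 2: levels.** List representatives $C_1,\dots,C_N$ of the conjugacy classes of levels, with larger levels first: if $C_i$ is conjugate into $C_j$, then $j\le i$. Put
$$\Phi_j=\Phi_{j-1}\cap\ker\pi_{C_j}.$$

Fix $j$ and $v\in\Gamma_{C_j}$. Let $\mathcal U$ consist of the members of $\mathcal C_v$ conjugate to some $C_i$ with $i\ge j$. This is a lower set in which $C_j$ is maximal. By Proposition 8.1, $\Phi_{j-1}$ is $v$-tame on the vertex groups of $T_{\mathcal U}$. Each group $W_{C_j}\cap X$, with $X$ a block, lies in one of them.

By Proposition 9.2(2), the homomorphism
$$\Phi_{j-1}\to\prod_i\mathrm{Out}(L_i)$$
associated with $C_j$ has virtually polycyclic image. Let $\Phi_{j-1}'$ be its kernel.

By Proposition 5.2, a finite-index subgroup of $M_{C_j}$ lies in $\Phi_{j-1}$, and hence in $\Phi_{j-1}'$. Therefore $\pi_{C_j}$ identifies $\Phi'_{j-1}/\Phi_j$ with a finite-index subgroup of $\mathfrak M_{C_j}$.

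Finally, apply Proposition 8.1 with $\mathcal U=\emptyset$, for which the tree is a point. It shows that $\Phi_N$ is $v$-tame on $G$ for all $v$. By Proposition 9.2(1), $\Phi_N$ is virtually polycyclic.

**Step 3: removing torsion.** We have filtered $O^*$ by the successive kernels of finitely many homomorphisms, each defined on all of $O^*$. The last is the inclusion into $\mathrm{Out}(G)$. In each target, choose a finite-index subgroup as follows.

- In $\mathrm{Mod}(\Sigma)$, choose one of type F [Iv].
- In $\mathrm{GL}(\Lambda)$, take the level-$3$ congruence subgroup.
- In $\mathfrak G_C^0$, take the subgroup acting trivially on $H_1(Q_C;\mathbb Z/3)$.
- In $\prod_i\mathrm{Out}(L_i)$ and in $\mathrm{Out}(G)$, choose one whose intersection with the relevant virtually polycyclic image is torsion-free.

The last choice is possible because these targets are residually finite [AMS], and a virtually polycyclic group has finitely many conjugacy classes of torsion elements.

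Let $O^{**}$ be the intersection of the preimages of the chosen subgroups. It has finite index in $\mathrm{Out}(G;\mathcal H_0^t)$. Intersect the filtration with $O^{**}$, and refine it using Proposition 10.2 and the sequence (5.1). Every factor is then of one of the five kinds in Theorem B.

Each factor is also of type F. This is standard for special groups and for torsion-free virtually polycyclic groups. For torsion-free finite-index subgroups of $\mathrm{GL}_n(\mathbb Z)$ it is due to Borel and Serre [BS]. For the mapping class factors it holds by our choice, and for the Fouxe-Rabinovitch factors it follows from Lemma 11.1. This proves Theorem B, and hence Theorem A. ∎

## References

[Ab] A. Abgrall, *Relative untwisted outer space for right-angled Artin groups*, arXiv:2503.09588.

[AMS] Y. Antolín, A. Minasyan, A. Sisto, *Commensurating endomorphisms of acylindrically hyperbolic groups and applications*, Groups Geom. Dyn. 10 (2016).

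[BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[Da] M. Day, *Full-featured peak reduction in right-angled Artin groups*, Algebr. Geom. Topol. 14 (2014).

[DW] M. Day, R. Wade, *Relative automorphism groups of right-angled Artin groups*, J. Topol. 12 (2019).

[F1] E. Fioravanti, *On automorphisms and splittings of special groups*, Compos. Math. 159 (2023).

[F2] E. Fioravanti, *Growth of automorphisms of virtually special groups*, arXiv:2501.12321.

[F3] E. Fioravanti, *Generators for automorphisms of special groups*, arXiv:2601.22789.

[Ge] R. Geoghegan, *Topological Methods in Group Theory*, Springer, 2008.

[Gu] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).

[GL1] V. Guirardel, G. Levitt, *The outer space of a free product*, Proc. London Math. Soc. 94 (2007).

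[GL2] V. Guirardel, G. Levitt, *Deformation spaces of trees*, Groups Geom. Dyn. 1 (2007).

[GL3] V. Guirardel, G. Levitt, *McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms*, Algebr. Geom. Topol. 15 (2015).

[GL4] V. Guirardel, G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).

[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Iv] N. Ivanov, *Complexes of curves and the Teichmüller modular group*, Russian Math. Surveys 42 (1987).

[SW] M. Sageev, D. Wise, *Cores for quasiconvex actions*, Proc. Amer. Math. Soc. 143 (2015).
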